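\documentclass[oneside,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}\newcommand{\ii}{\sqrt{-1}}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Stability conditions and mirror symmetry for hypertoric varieties}
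\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the whole complex moduli space of a smooth hypertoric variety, in any dimension, lifts to the space of Bridgeland stability conditions on the Fukaya category of its core. The central charge is the period of the holomorphic volume form. The main tool is a maximum principle, which shows that every space of stability conditions satisfies the continuity principle of Hartogs.
\end{abstract}
\maketitle

\section{Introduction}

Mirror symmetry exchanges the complex moduli of a Calabi--Yau manifold with the complexified K\"ahler moduli of its mirror. The special Lagrangians of Strominger--Yau--Zaslow \cite{SYZ} depend on these complex moduli. The Fukaya category, which is the subject of homological mirror symmetry \cite{Kon}, does not.

Douglas \cite{Dou} and Bridgeland \cite{Br} proposed that the complex structure reappears as a stability condition. The prediction is that the universal cover of the complex moduli space maps to the space of stability conditions on the Fukaya category, with central charge $L\mapsto\int_L\Omega$. It is the categorical half of the program of Thomas--Yau \cite{TY} and Joyce \cite{Joy}.

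The prediction is known for flat surfaces \cite{HKK}, for Kleinian singularities \cite{Th,BrK}, for threefolds built from quadratic differentials \cite{BS}, and for $A_n$ Milnor fibers \cite{Ik}. Its mirror form is known for local $\mathbb P^2$ \cite{BM}. In these examples the periods reduce to integrals on a curve. For Slodowy varieties of any dimension, Anno--Bezrukavnikov--Mirkovi\'c \cite{ABM} construct stability conditions near the real locus of the parameter space. The difficulty away from that locus is that periods of objects have complex zeros off the discriminant. One must show that an object is never stable at a zero of its period.

Lau and Zheng \cite{LZ} proposed hypertoric varieties as local models for mirror symmetry of holomorphic symplectic manifolds, and constructed their SYZ mirrors. Their resolution of the mirror depends on the complex moment parameter, taken near a tropical limit. Gammage--McBreen--Webster \cite[Section 1.2]{GMW} conjectured, for multiplicative hypertoric varieties, that every value of the corresponding parameter determines a stability condition. In this paper we prove Bridgeland's prediction for all the (additive) hypertoric varieties considered in \cite{LZ}.

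The paper is organized as follows. Section \ref{review} recalls the categories attached to a hypertoric variety and describes wall-crossing. Section \ref{max} proves the maximum principle and some gluing lemmas. In Section \ref{half} we enlarge the category by noncompact Lagrangians and weight the periods by $e^{-t\xi}$. For large $t$ the walls decouple, and we construct stability conditions over a half-plane of parameters. The continuity principle then carries them to all $t>0$. In Section \ref{compact} we let $t\to0$ and glue the half-planes together. The results are the following.

\begin{theorem}\label{main}
Let $\fM$ be a smooth affine hypertoric variety of complex dimension $2d$. Let $\cM$ be its space of complex moment parameters with the discriminant removed, and let $\cF$ be the category generated by the components of the core. The period map $\lambda\mapsto Z_\lambda=\int\Omega_\lambda$ lifts to a holomorphic map
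\[
\widetilde{\cM}\longrightarrow\Stab(\cF)
\]
from the universal cover of $\cM$. At a real base point the stable objects are, up to shift, the special Lagrangian components of the core.
\end{theorem}

The notation is explained in Section \ref{review}. The second result holds for any triangulated category $\cD$, with central charges factoring through a lattice of finite rank.

\begin{theorem}\label{hartogs}
Let $D\subset\C$ be a closed disc or rectangle. Let $Z^s_z$, for $s\in[0,1]$ and $z\in D$, be a continuous family of central charges which is holomorphic in $z$. Every lift to $\Stab(\cD)$ of its restriction to $(\{0\}\times D)\cup([0,1]\times\partial D)$ extends to $[0,1]\times D$.
\end{theorem}

We now describe what is taken from earlier work, and what remains open.

The algebras, standard modules and derived equivalences of Section \ref{review} are due to Braden--Licata--Proudfoot--Webster \cite{BLPW}. We include the short proofs that we need. C\^ot\'e--Gammage--Hilburn \cite{CGH} identified these categories with Fukaya categories. That identification gives Theorem \ref{main} its symplectic meaning, and is not used in any proof.

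Our construction near a wall follows \cite{ABM}. Gluing of stability conditions goes back to Macr\`i \cite{Mac} and Collins--Polishchuk \cite{CP}. Separation of masses is studied in \cite{BPPW}, and the use of exponential central charges to reach a semiorthogonal decomposition is suggested by \cite{HL}. Theorem \ref{hartogs} is modeled on the Kontinuit\"atssatz of several complex variables. We do not know an earlier reference for it.

We do not show that the stable objects at nonreal parameters are represented by special Lagrangians. We also do not treat multiplicative hypertoric varieties, so the conjecture of \cite{GMW} itself remains open.

\section{Review of hypertoric varieties}\label{review}

\subsection{Hyperplane arrangements and periods}
Let $u_1,\dots,u_n$ be nonzero vectors spanning $\mathfrak t^d=\R^d$. For $\lambda\in\C^n$ put $\ell_i(v)=\langle v,u_i\rangle-\lambda_i$. A \emph{circuit} is a minimal subset $C$ for which there is a linear relation $\sum_{i\in C}\gamma_iu_i=0$. It defines a \emph{wall} $\sum\gamma_i\lambda_i=0$. The union of the walls is the discriminant $\Sigma$, and
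\[
\cM=(\C^n\setminus\Sigma)/\C^d,
\]
where $\C^d$ acts by translating $v$. Components of $\R^n\setminus\Sigma$ are called \emph{chambers}. For real $\eta\notin\Sigma$ the hyperplanes $\ell_i=0$ form a simple arrangement in $\R^d$. The components of its complement are called \emph{regions}.

Suppose that the $u_i$ are integral and unimodular, and let $K_\C$ be the kernel of the map $(\C^\times)^n\to(\C^\times)^d$ which they define. For $\lambda\notin\Sigma$,
\[
\fM_\lambda=\{z_iw_i=\ell_i(v),\ i=1,\dots,n\}/K_\C
\]
is a smooth affine hyper-K\"ahler variety; see \cite[Section 2]{LZ}. Its holomorphic volume form $\Omega_\lambda$ is the top power of the holomorphic symplectic form. For real $\lambda$ each compact region is the moment polytope of a special Lagrangian toric manifold in $\fM_\lambda$, and these form the \emph{core}. We normalize $\Omega_\lambda$ so that their periods are the volumes of the regions. The periods extend to homogeneous polynomials of degree $d$ in $\lambda$.

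The proofs below use neither integrality nor unimodularity.

\subsection{The categories}
Let $S=\operatorname{Sym}(\mathfrak t^d_\C)$. Let $R$ be the free $S$-module on symbols $p_{\beta\gamma}$, for $\beta,\gamma\in\{\pm\}^n$, with the $S$-algebra structure
\[
p_{\beta\gamma}\,p_{\gamma\delta}=\Big(\prod_{i:\ \beta_i=\delta_i\ne\gamma_i}u_i\Big)p_{\beta\delta},
\]
all other products being zero. Put $e_\beta=p_{\beta\beta}$.

Fix a real $\eta\notin\Sigma$ and label each region by the signs of the $\ell_i$ on it. Let $e$ be the sum of the $e_\beta$ over all regions, and let $R_\eta=eRe$. Every sign vector $\beta$ gives an $R_\eta$-module $P_\beta=eRe_\beta$. If $\beta$ is a region then $P_\beta$ is projective, and we write $L_\beta$ for its one-dimensional graded simple quotient.

Fix a generic linear function $\xi$ on $\R^d$. Call a region \emph{bounded} if $\xi$ is bounded below on it. Let $\cA_\eta$ be the category of finite length $R_\eta$-modules whose composition factors are $L_\beta$ with $\beta$ bounded. Let $\cD_\eta$ be the category of bounded complexes of $R_\eta$-modules with cohomology in $\cA_\eta$. Let $\cF_\eta\subset\cD_\eta$ be the triangulated subcategory generated by the $L_\beta$ with $\beta$ compact. All three depend only on the chamber of $\eta$.

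The category $\cA_\eta$ is the hypertoric category $\mathcal O$ of \cite{BLPW}. By \cite{CGH}, $\cD_\eta$ is a partially wrapped Fukaya category of $\fM_\eta$, and the $L_\beta$ with $\beta$ compact correspond to the components of the core. The category $\cF$ of Theorem \ref{main} is $\cF_\eta$ for a real base point $\eta$.

Write $\beta^J$ for $\beta$ with the signs in $J$ reversed. For $I\subset\{1,\dots,n\}$ let $K(\beta,I)$ be the Koszul complex whose term in degree $-i$ is $\bigoplus_{J\subset I,\,|J|=i}P_{\beta^J}$. Its differentials are right multiplications by $\pm p_{\beta^J\beta^{J\setminus j}}$. The multiplication rule gives two facts.
\begin{itemize}
\item[(K1)] The complex $e_\gamma K(\beta,I)$ is contractible if $\gamma_i\ne\beta_i$ for some $i\in I$. Otherwise it is the Koszul complex of $S$ on $(u_i)_{i\in I}$.
\item[(K2)] The dual complex, with terms $e_{\beta^J}Re_\gamma$, is contractible if $\gamma_i=\beta_i$ for some $i\in I$.
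\end{itemize}

\subsection{Standard objects and central charges}
A \emph{basis} is a subset $B$ such that $(u_i)_{i\in B}$ is a basis of $\mathfrak t^d$. It determines a vertex $v_B$, with \emph{height} $h_B=\xi(v_B)$. Both are linear in $\lambda$. The hyperplanes in $B$ bound a unique closed orthant on which $\xi$ has its minimum at $v_B$. We call it the \emph{cone} of $B$.

Let $\beta(B)$ be the region in this cone adjacent to $v_B$. The map $B\mapsto\beta(B)$ is a bijection from bases to bounded regions. Let $\succeq$ be the partial order generated by the relations $B\succeq B'$ when $v_B$ lies in the cone of $B'$.

\begin{lemma}\label{standard}
The complex $K(\beta(B),B)$ resolves a module $\Delta_B\in\cA_\eta$. Its composition factors are the $L_\gamma$ with $\gamma$ in the cone of $B$, each occurring once. The $\Delta_B$ form a full exceptional collection in $\cD_\eta$. We have $\RHom(\Delta_B,\Delta_{B'})=0$ unless $B\succeq B'$, and $\dim\Hom(\Delta_B,\Delta_{B'})\le1$.
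\end{lemma}

\begin{proof}
The first two claims follow from (K1), since $(u_i)_{i\in B}$ is a regular sequence with quotient $\C$. The sign vectors $\beta(B)^J$, $J\subset B$, are the regions adjacent to $v_B$. So $\RHom(\Delta_B,E)$ is the total complex of the spaces $e_{\beta(B)^J}E$. This gives the statements about morphisms. The $\Delta_B$ generate because their composition factors are unitriangular.
\end{proof}

For $t>0$ and $\lambda\in\C^n$ define a central charge on $\cD_\eta$ by
\begin{equation}\label{charge}
Z^t_\lambda(\Delta_B)=t^{-d}c_B\,e^{-th_B(\lambda)} .
\end{equation}
Here $c_B>0$ is chosen so that, for real $\lambda$, this is the integral of $e^{-t\xi}$ over the cone. By Lemma \ref{standard},
\[
Z^t_\eta(L_\beta)=\int_\beta e^{-t\xi}.
\]
On $K_0(\cF_\eta)$ the negative powers of $t$ in $Z^t_\lambda$ have coefficients which are polynomial in $\lambda$ and vanish on a chamber. So there $Z^t_\lambda$ is entire in $(t,\lambda)$, and $Z^0_\lambda$ is the period $Z_\lambda$.

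\subsection{Circuits and wall-crossing}
Let $\eta_+$ and $\eta_-$ lie on the two sides of a generic point of the wall of a circuit $C$, with $|C|=k+1$. At that point the hyperplanes in $C$ meet in a flat of codimension $k$.

Each region of the flat gives a \emph{vanishing} region $\alpha$ for $\eta_+$, which is replaced by $\alpha^C$ for $\eta_-$. The signs $\alpha|_C$ are the same for all $\alpha$, and do not occur for $\eta_-$. The opposite signs do not occur for $\eta_+$. All other regions are \emph{common} to both sides. They include the $\alpha^J$ with $\emptyset\ne J\subsetneq C$. If some $\alpha^J$ is bounded, or compact, then so are $\alpha$ and $\alpha^C$.

Recall that a \emph{length heart} is the heart of a bounded $t$-structure which has finite length and finitely many simple objects.

\begin{prop}\label{wall}
There is an equivalence $\cD_+\cong\cD_-$ which preserves $\cF$ and each class $[\Delta_B]$. Under it there are length hearts $\cA_+=\cA^{(0)},\cA^{(1)},\dots,\cA^{(k)}=\cA_-$ with $\cA^{(j+1)}\subset\langle\cA^{(j)},\cA^{(j)}[-1]\rangle$. The simple objects of $\cA^{(j)}$, indexed by bounded regions, are
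\begin{enumerate}
\item $L^+_\alpha[-j]$, for $\alpha$ vanishing;
\item $L^-_\beta$, for $\beta=\alpha^J$ with $1\le|J|\le j$;
\item $L^+_\beta$, for all other common $\beta$.
\end{enumerate}
In case (2) we have $[L^-_\beta]=[L^+_\beta]-(-1)^{|J|}[L^+_\alpha]$.
\end{prop}

\begin{proof}
Work with modules over $R_-$. For vanishing $\alpha$ the complex $K_\alpha=K(\alpha,C)$ is exact by (K1). So it is a projective resolution of $P_\alpha$. By (K2), $\RHom(P_\alpha,P_\gamma)=e_\alpha Re_\gamma$ for every region $\gamma$ of $\eta_+$.

Cut $K_\alpha$ into short exact sequences
\begin{equation}\label{ses}
0\to Q^{j+1}_\alpha\to K_\alpha^{-j-1}\to Q^j_\alpha\to0\qquad(0\le j<k),
\end{equation}
with $Q^0_\alpha=P_\alpha$ and $Q^k_\alpha=P_{\alpha^C}$. Let $T^j$ be the sum of all the $Q^j_\alpha$ and all the common $P_\beta$. We have $\Ext^{>0}(Q^j_\alpha,P_\beta)=0$ for common $\beta$. So \eqref{ses} gives, for $i>0$,
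\[
\Ext^i(Q^j_\alpha,Q^j_{\alpha'})=\Ext^{i+k-j}(Q^j_\alpha,Q^k_{\alpha'}).
\]
This vanishes, since $Q^j_\alpha$ has projective dimension at most $k-j$. Thus $T^j$ is a tilting module. The module $T^k$ is free and $T^0$ has endomorphism algebra $R_+$, which gives a derived equivalence.

By exactness of $K_\alpha$, the object $L^+_\beta$ involves only the regions $\beta$ and $\alpha^C$ of $\eta_-$, and the latter only if $\beta=\alpha^J$. The same holds with the sides exchanged. Hence the equivalence preserves $\cD$ and $\cF$.

Exactness also gives
\[
\sum_{J\subset C}(-1)^{|J|}\chi(P_{\alpha^J},E)=0\quad\text{for all }E .
\]
This yields the formula for $[L^-_\beta]$. The function of $\gamma$ which is $1$ when $\gamma|_B=\beta(B)|_B$ and $0$ otherwise satisfies the same relation, because $C\not\subset B$. So $[\Delta_B]$ is preserved.

The module $Q^j_\alpha$ can be built from $K^0_\alpha,\dots,K^{-j}_\alpha$, and also from $K^{-j-1}_\alpha,\dots,K_\alpha^{-k-1}$. It follows that $\RHom(T^j,-)$ sends the listed objects to distinct one-dimensional modules in degree zero. These objects generate $\cD$, so their extension closure $\cA^{(j)}$ is a length heart. The inclusion of hearts follows from \eqref{ses}.
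\end{proof}

At the point of the wall, group the bases into \emph{clusters} according to their vertex. A cluster $g$ is a single basis, or consists of $k+1$ bases $B'\cup C\setminus\{i\}$ with $i\in C$. Assume that distinct clusters have distinct heights $h_g$, as is true generically. In a cluster of the second kind, number the standard objects $\Delta_{g,0},\dots,\Delta_{g,k}$ by increasing height on the positive side. Put
\[
\Delta^+_{g,i}=[\Delta_{g,i}]-[\Delta_{g,i+1}]+\cdots,\qquad
\Delta^-_{g,i}=[\Delta_{g,i}]-[\Delta_{g,i-1}]+\cdots .
\]

\begin{lemma}\label{classes}
For a bounded vanishing region $\alpha$, the class $[L^+_\alpha]$ is some $\Delta^+_{g,0}$ plus a combination of the $\Delta^+_{g',0}$ with $h_{g'}>h_g$. Modulo higher clusters, each other simple object of $\cA^{(j)}$ has class $[\Delta_B]$ for a singleton $B$, or $\Delta^+_{g,i}$ with $i>j$, or $\Delta^-_{g,i}$ with $i<j$.
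\end{lemma}

\begin{proof}
Identify $C$ with $\{0,\dots,k\}$ by the numbering in $g$. Rescale the $\ell_i$, $i\in C$, to functions $y_i$ which are positive on vanishing regions and whose sum is a positive constant. The cone of the $i$-th basis is given by $y_l\le0$ for $l<i$, by $y_l\ge0$ for $l>i$, and by signs on $B'$ which do not depend on $i$.

So $\Delta^+_{g,i}$ is the sum of the simple classes of the regions which have these signs on $B'$ and on which $y_l<0$ exactly for $l<i$. One of these regions is $\alpha^{\{0,\dots,i-1\}}$, with $\alpha$ vanishing, and its minimum lies in $g$. The others have their minima in higher clusters. For $i=0$ they are all vanishing. The lemma now follows from Proposition \ref{wall} and the identity $\Delta^+_{g,i}-(-1)^i\Delta^+_{g,0}=\Delta^-_{g,i-1}$.
\end{proof}

\section{A maximum principle for stability conditions}\label{max}

\subsection{Stability conditions}
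All stability conditions $\sigma=(Z,\cP)$ are assumed to have the support property with respect to a class map $v$ to a lattice. For our categories the lattice is $K_0$. The mass $m_\sigma(E)$ is the sum of $|Z|$ over the stable factors of $E$. We use the following standard facts \cite{Br,BM}.
\begin{itemize}
\item $\Stab$ is Hausdorff and $\sigma\mapsto Z$ is a local homeomorphism. If $\|v(E)\|\le M|Z(E)|$ for all $\sigma$-semistable $E$, then the ball of radius $c/M$ about $Z$ lifts, for a universal $c>0$.
\item If $\sigma'\to\sigma$, then the extreme phases $\phi^\pm(E)$ and $\log m(E)$ converge uniformly in $E$.
\item A stable object remains stable in a neighborhood.
\end{itemize}
Lifts of a connected family are therefore determined by one value. By the monodromy theorem, if all paths in a homotopy lift from a continuous family of initial points, then their lifts form a continuous family.

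A \emph{chart} for $Z$ is a pair $(\cA,\phi)$, where $\cA$ is a length heart and $Z$ maps its simple objects into $\{re^{\pi\ii\psi}:r>0,\ \phi<\psi<\phi+1\}$. It defines a stability condition with $\cP(\phi,\phi+1]=\cA$, depending continuously on $Z$. The number $\phi$ is then a \emph{gap}, meaning that no semistable object has phase near $\phi$. Conversely, when the lattice is $K_0$, every gap gives a chart.

\begin{lemma}\label{charts}
Two charts $(\cA,\phi)$ and $(\cA',\phi')$ for $Z$, with $\phi\le\phi'\le\phi+1$ and $\cA'\subset\langle\cA,\cA[1]\rangle$, define the same stability condition.
\end{lemma}

\begin{proof}
The heart $\cA'$ is the tilt of $\cA$ at the torsion pair $(\cA\cap\cA',\cA\cap\cA'[-1])$. The first class is closed under quotients and its nonzero objects have phase greater than $\phi'$. The second is closed under subobjects and its nonzero objects have phase less than $\phi'$. So this is the Harder--Narasimhan torsion pair at $\phi'$.
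\end{proof}

\subsection{The maximum principle}
A \emph{size} $\ell(E)$ will mean one of two things. It is either the norm $\|v(E)\|$, or the total length of the cohomology of $E$ in a length heart, with positive weights on the simple objects. In the second case we work in the component of $\Stab$ containing that heart. Put
\[
\rho(\sigma)=\sup_{E\ne0}\frac{\ell(E)}{m_\sigma(E)} .
\]
This is finite and continuous. For the norm, it is the best constant in the support property.

\begin{prop}\label{subharmonic}
Let $z\mapsto\sigma_z$ be a holomorphic map from a domain in $\C$ to $\Stab(\cD)$. Then $\log\rho(\sigma_z)$ is subharmonic. So is $\log m_{\sigma_z}(E)$ for each $E\neq0$.
\end{prop}

\begin{proof}
Rescale $\ell$ so that its nonzero values are at least $1$. For $0<\epsilon<1$ put $\rho_\epsilon=\sup_E\ell(E)^{1-\epsilon}/m(E)$. This function is continuous and increases to $\rho$ as $\epsilon\to0$. So it suffices to treat $\rho_\epsilon$.

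Fix $z_0$. The function $\ell^{1-\epsilon}$ is subadditive on triangles, and $m$ is additive over stable factors. Hence the supremum at $z_0$ may be taken over stable objects. The ratio is at most $\rho\,\ell(E)^{-\epsilon}$, and only finitely many pairs $(\ell(E),v(E))$ have bounded $\ell(E)$. So the supremum is attained by a stable object $E$. It stays stable near $z_0$, where therefore
\[
\log\rho_\epsilon(\sigma_z)\ge(1-\epsilon)\log\ell(E)-\log|Z_z(E)| ,
\]
with equality at $z_0$. The right side is harmonic. Thus $\log\rho_\epsilon$ satisfies the sub-mean inequality on all small circles about $z_0$.

For the second claim let $E_i$ be the Harder--Narasimhan factors of $E$ at $z_0$. Their phases remain in disjoint intervals nearby. So $m_{\sigma_z}(E)\ge\sum|Z_z(E_i)|$, with equality at $z_0$. The logarithm of the right side is subharmonic, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hartogs}]
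Take $\ell=\|v\|$. By compactness $\rho\le M$ on $[0,1]\times\partial D$. Suppose that the lift has been extended to $[0,s]\times D$. Then $\rho\le M$ on $\{s\}\times D$ by Proposition \ref{subharmonic}. So the lift extends to $[0,s+\epsilon]\times D$, with $\epsilon>0$ independent of $s$. By uniqueness of lifts it agrees with the given one on the boundary.
\end{proof}

\subsection{Gluing}\label{gluing}
Let $\cD$ be a $\Hom$-finite category with a full exceptional collection $\{\Delta_B\}$. Partition the collection in any way into \emph{levels} $1,\dots,m$. Let $\cD_i$ be generated by the levels up to $i$, and put $\cG_i=\cD_i/\cD_{i-1}$. The $\cD_i$ are admissible.

By \cite[1.4]{BBD}, length hearts on the $\cG_i$ glue to a length heart on $\cD$. It is the unique heart which restricts to each $\cD_i$ and induces the given hearts. Its simple objects of level $i$ lie in $\cD_i$ and map to the simple objects of $\cG_i$. Gluing preserves inclusions of aisles.

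\begin{lemma}\label{glue}
Let $P$ be compact and let $\sigma_{i,p}\in\Stab(\cG_i)$ be continuous in $p\in P$. Suppose that for each $p$ they have a common gap. Let $Z_{\nu,p}$, $\nu=1,2,\dots$, be continuous families of central charges on $\cD$. Suppose that there are $\epsilon_{i,\nu}>0$ with $\epsilon_{i-1,\nu}/\epsilon_{i,\nu}\to0$ and
\[
Z_{\nu,p}(\Delta_B)/\epsilon_{i,\nu}\to Z_{i,p}(\Delta_B)\quad\text{uniformly in $p$, for $B$ of level $i$.}
\]
Then $Z_{\nu,p}$ lifts over $P$ for large $\nu$.

Moreover, given $\kappa>0$, the following holds for large $\nu$. If $\phi$ has distance at least $\kappa$ from all phases of all the $\sigma_{i,p}$, then the heart glued from the $\cP_{i,p}(\phi,\phi+1]$ gives a chart for this lift.
\end{lemma}

\begin{proof}
Take $\kappa$ so small that such a $\phi$ exists for every $p$. The pairs $(p,\phi)$ form a compact set modulo integer shifts, and the glued heart is locally constant on it. So only finitely many hearts occur. The class of a simple object of level $i$ is its class in $\cG_i$ plus terms of lower level, whose charges are $o(\epsilon_{i,\nu})$. Hence these hearts are charts for large $\nu$. Different choices of $\phi$ give the same stability condition by Lemma \ref{charts}.
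\end{proof}

\begin{lemma}\label{exceptional}
Let $E_1,\dots,E_N$ be a full exceptional collection with no negative Ext groups, and with $\RHom(E_i,E_l)=0$ for $i>l$. Write $Z(E_i)=r_ie^{\pi\ii\psi_i}$ with $r_i>0$. Suppose that $\psi_{i+1}\ge\psi_i+1$ for all $i$, or that $N=2$, $\psi_2>\psi_1$ and $\dim\Hom(E_1,E_2)\le1$. Then $Z$ lifts, continuously in $(r,\psi)$, with $E_i$ stable of phase $\psi_i$. Only finitely many phases occur modulo $\Z$.
\end{lemma}

\begin{proof}
Choose $\phi$ and integers $n_1>\dots>n_N$ with $\psi_i+n_i\in(\phi,\phi+1)$. The $E_i[n_i]$ are the simple objects of a length heart \cite{Mac}, which is a chart. Different choices agree by Lemma \ref{charts}. In the first case every $\phi\notin\bigcup(\psi_i+\Z)$ can be used. In the second case the heart has at most three indecomposable objects.
\end{proof}

\begin{lemma}\label{poset}
Let $\cD=\cD_\eta$ and write $Z(\Delta_B)=r_Be^{\pi\ii\psi_B}$. For every $M$ there is $\epsilon>0$ such that $Z$ lifts continuously over
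\[
\{|\psi_B|\le M\text{ for all }B,\quad 0<r_B\le\epsilon\,r_{B'}\text{ whenever }B\succ B'\}.
\]
Its charts are glued from shifts of the $\Delta_B$. When all $|\psi_B|$ are small, $(\cA_\eta,-\frac12)$ is a chart.
\end{lemma}

\begin{proof}
Choose $\phi$ at a definite distance from all $\psi_B+\Z$, and let $\psi_B+n_B\in(\phi,\phi+1)$. Take a linear extension of $\succeq$, with one basis in each level and larger bases first. Glue the hearts generated by the $\Delta_B[n_B]$.

Two adjacent incomparable bases generate a direct sum in the corresponding subquotient. So the glued heart does not depend on the linear extension. We may put the bases $B'\succeq B$ first. This shows that the simple object indexed by $B$ has class $(-1)^{n_B}[\Delta_B]$ plus terms with $B'\succ B$. Only finitely many hearts occur, so they are charts for small $\epsilon$. They agree by Lemma \ref{charts}. If all $n_B=0$, the glued heart is $\cA_\eta$ by Lemma \ref{standard}.
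\end{proof}

\section{Stability conditions over a half-plane}\label{half}

Let $\eta_0,\omega\in\R^n$ be generic and put $\eta(z)=\eta_0+z\omega$, where $z=x+\ii y$. The real line meets $\Sigma$ at generic points of walls, say at $x_1>\dots>x_m$. The slopes $a_B$ of the functions $h_B(\eta(z))$ are distinct.

We identify all the categories $\cD_{\eta(x)}$ by Proposition \ref{wall}, with the positive side on the right. This gives one category $\cD$ with hearts $\cA_x$. For $x>x_1$ the heart is $\cA_\omega$. Write $Z^t_z=Z^t_{\eta(z)}$, and let $\HH$ be the upper half-plane. The chosen phase of $Z^t_z(\Delta_B)$ is $-ta_By/\pi$.

\begin{theorem}\label{halfplane}
For every $t>0$ the family $Z^t_z$ lifts to $\Stab(\cD)$ over $\overline\HH\setminus\{x_1,\dots,x_m\}$, with $\cP(0)=\cA_x$ at real points.
\end{theorem}

\subsection{Boundary values}\label{boundary}
Three parts of the half-plane lift directly.

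(a) \emph{A neighborhood of the real axis.} Near a real point other than the $x_l$ we use the chart $(\cA_x,-\frac12)$. Near $x_l$, the charge of a vanishing region is $(z-x_l)^k$ times a function which is positive at $x_l$. The charges of the simple objects (2) and (3) of Proposition \ref{wall} are positive at $x_l$, being integrals over open regions. So $\cA^{(j)}$ gives a chart where
\[
|k\arg(z-x_l)-j\pi|\le2\pi/3 .
\]
These charts agree by Lemma \ref{charts}. The neighborhood can be chosen locally uniformly in $t$.

(b) \emph{The set $ty\ge Y$}, where $Y$ is fixed with $Y|a_B-a_{B'}|\ge\pi$ for all $B\ne B'$. Here we apply Lemma \ref{exceptional} to the standard objects of $\cA_\omega$, ordered by decreasing $a_B$.

(c) \emph{Vertical segments far from the walls.} If $v_B$ is in the cone of $B'$, then $h_B-h_{B'}\ge c|v_B-v_{B'}|$. The vector $v_B-v_{B'}$ is a nonconstant affine function of $x$ which can vanish only at some $x_l$. Hence
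\[
h_B-h_{B'}\ge c\,\dist(x,\{x_l\})\qquad\text{for }B\succ B' .
\]
By Lemma \ref{poset}, the segment $0\le ty\le Y'$ above $x$ lifts from the real axis once $t\dist(x,\{x_l\})$ is large in terms of $Y'$. For $x>x_1$ this lift agrees with (b) where both are defined, since they have the same charts.

\subsection{Exponential sums}\label{sums}
We will deform a zero of order $k$ into $k$ simple zeros. Fix $a_0<\dots<a_k$, and let $m_i(\zeta)=c_ie^{-a_i\zeta}$ with $c_i>0$. Put
\[
p_i^+=m_i-m_{i+1}+\cdots,\qquad p_i^-=m_i-m_{i-1}+\cdots,\qquad p=p_0^+ .
\]
By Descartes' rule, $p$ has at most $k$ real zeros, counted with multiplicity.

\begin{lemma}\label{bonferroni}
Suppose that $p$ has real zeros $\zeta_1\ge\dots\ge\zeta_k$. For $1\le i\le k$ we have $p_i^+>0$ on $[\zeta_i,\infty)$ and $p^-_{i-1}>0$ on $(-\infty,\zeta_i]$.
\end{lemma}

\begin{proof}
We use induction on $k$. The substitution $\zeta\mapsto-\zeta$, $i\mapsto k-i$ exchanges the two claims, so we prove the first. It is clear for $i=k$. Let $i<k$.

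The function $q=p'+a_kp$ is a sum of the same kind with one term fewer. By Rolle's theorem it has zeros $\zeta_i'\in[\zeta_{i+1},\zeta_i]$. We have
\[
(e^{a_k\zeta}p^-_{i-1})'=e^{a_k\zeta}q^-_{i-1},\qquad(e^{a_k\zeta}p^+_i)'=e^{a_k\zeta}q^+_i .
\]
Integrating the first identity from $-\infty$ gives $p^-_{i-1}(\zeta_i')>0$. On $[\zeta_{i+1},\zeta_i]$ we have $p_i^+-p^-_{i-1}=(-1)^ip\ge0$. So $p_i^+(\zeta_i')>0$. The second identity then gives $p_i^+>0$ on $[\zeta_i',\infty)$.
\end{proof}

Now fix $c_0$. For $\tau\ge0$ let $c_i(\tau)$ be the coefficients for which $p$ has zeros $\zeta_i=-i\tau$, $1\le i\le k$. At $\tau=0$ this means a zero of order $k$. By Descartes' rule they are unique, positive and continuous in $\tau$. In Cramer's rule each determinant is asymptotic to a single term as $\tau\to\infty$. This gives
\begin{equation}\label{ratio}
m_i/m_{i-1}=(1+o(1))\,e^{-(a_i-a_{i-1})(\zeta-\zeta_i)}\qquad(\tau\to\infty).
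\end{equation}
Put $\Pi(\zeta)=\prod(\zeta-\zeta_i)$ and $\Theta(\zeta)=\sum\arg(\zeta-\zeta_i)$.

\begin{lemma}\label{args}
There is $\delta>0$ with the following property. Let $\tau\ge0$, $0<\Im\zeta\le\delta$ and $|\Theta(\zeta)-j\pi|\le2\pi/3$. Then $p/\Pi$ is nonzero, as are $p_i^+$ for $i>j$ and $p_i^-$ for $i<j$. The arguments of $p_i^\pm$ for these $i$, and of $p/\Pi$, are less than $1/100$ in absolute value. The same holds at limits of such points.
\end{lemma}

\begin{proof}
The condition on $\Theta$ places $\Re\zeta$ within $O(\delta)$ of $[\zeta_{j+1},\zeta_j]$, where $\zeta_0=\infty$ and $\zeta_{k+1}=-\infty$. For bounded $\tau$ and $\Re\zeta$ the claim follows by compactness, from Lemma \ref{bonferroni} and the positivity of $p/\Pi$ on $\R$.

Suppose that $\tau$ is bounded and $\Re\zeta\to\pm\infty$. Then each of the sums is asymptotic to one term. Suppose finally that $\tau\to\infty$. By \eqref{ratio}, each $p_i^\pm$ in question is asymptotic to $m_i$. On a disc of fixed radius about $\zeta$, the sum $p$ is asymptotic to one term, or to two consecutive terms with the simple zero $\zeta_i$. In all cases the arguments tend to zero uniformly as $\delta\to0$.
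\end{proof}

\subsection{Large $t$}
\begin{prop}\label{large}
Theorem \ref{halfplane} holds for all sufficiently large $t$.
\end{prop}

\begin{proof}
Fix a wall $x_l$ and put $\zeta=t(z-x_l)$. For each cluster $g$,
\begin{equation}\label{cluster}
Z^t_z(\Delta_{g,i})=t^{-d}e^{-th_g}\,m_{g,i}(\zeta),
\end{equation}
where $m_{g,i}$ is a positive multiple of $e^{-a_{g,i}\zeta}$. If $g$ is not a singleton, the alternating sum of the $m_{g,i}$ has a zero of order $k$ at $0$, since it is an integral over vanishing regions. So the $m_{g,i}$ are the functions of Section \ref{sums} at $\tau=0$.

Letting $\tau$ vary in \eqref{cluster} defines a deformation $Z^{t,\tau}$ of the central charge. Singletons are left unchanged. Choose $\delta<Y$ as in Lemma \ref{args} for all clusters, and so small that $|a_B|\delta<1/100$ for all $B$.

Use the standard objects of the positive side, and take the clusters as levels, highest first. The subquotient $\cG_g$ has the exceptional collection $\Delta_{g,k},\dots,\Delta_{g,0}$, with the same morphisms as in $\cD$. Give it the central charge $\Delta_{g,i}\mapsto m_{g,i}(\zeta)$. For every $\tau$, Lemma \ref{exceptional} lifts this central charge on the line $\Im\zeta=Y$. Let $N$ be the number of bases.

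\smallskip
\textbf{Step 1.} \emph{For $\tau=\tau_0$ large, the lift on $\cG_g$ extends over the strip $\delta\le\Im\zeta\le Y$. At each point its gaps have measure greater than $1-1/N$ in $\R/\Z$.}

It suffices to lift each vertical segment from its top. Suppose that the claim fails on the segments $\Re\zeta=x'_\nu$ for a sequence $\tau_\nu\to\infty$. Pass to a subsequence along which all ratios $|m_{g,i}/m_{g,i'}|$ converge in $[0,\infty]$. Group the indices into levels of comparable mass, lightest first.

By \eqref{ratio}, the second differences of $\log|m_{g,i}|$ in $i$ tend to $-\infty$. So a level has at most two elements. If it has two, say $i<i'$, then the lighter objects are exactly those with index outside $[i,i']$. Dividing by these does not change $\RHom(\Delta_{g,i'},\Delta_{g,i})$, by semiorthogonality. The phase of $m_{g,i'}$ is less than that of $m_{g,i}$ on the whole segment.

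Lemma \ref{exceptional} therefore applies to each level, and only finitely many phases occur. Lemma \ref{glue}, with $P=[\delta,Y]$, lifts the segment for large $\nu$, with the required gaps. At the top its chart is the heart generated by shifts of the $\Delta_{g,i}$, since that heart induces the correct heart on each level. So the lift starts at the given point. This is a contradiction.

\smallskip
\textbf{Step 2.} \emph{The rectangle $D=\{|\Re\zeta|\le X,\ \delta\le\Im\zeta\le Y\}$ lifts.} We choose $X$ large in terms of $\tau_0$, and then $t$ large in terms of $X$.

The ratios of the factors $e^{-th_g}$ tend to $0$ or $\infty$ as $t\to\infty$. By Step 1 the stability conditions on the $\cG_g$ have a common gap at each point. So Lemma \ref{glue} lifts $Z^{t,\tau_0}$ over $D$. We lift the four sides of $D$ for all $\tau\in[0,\tau_0]$.

\emph{Top.} Apply Lemma \ref{glue} to the stability conditions given by Lemma \ref{exceptional} on the $\cG_g$. At $\tau_0$ this is the restriction of the lift over $D$.

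\emph{Right and left.} Apply Lemma \ref{poset} to $\cA_+$ and $\cA_-$ respectively. Its mass hypothesis holds within a cluster because $X$ is large, and between clusters because $t$ is large. At the top right corner the charts are those of the top side.

\emph{Bottom.} We lift the whole layer $|\Re\zeta|\le X$, $0<\Im\zeta\le\delta$. Let $|\Theta-j\pi|\le2\pi/3$ and consider the classes in Lemma \ref{classes}. For large $t$ the higher clusters make a negligible contribution. For a vanishing region this is because every $Z(\Delta^+_{g',0})$ is $\Pi(\zeta)$ times a nowhere vanishing function. For the other simple objects it is because the leading term is nonzero on a compact set.

By Lemma \ref{args}, the charge of each $L_\alpha^+[-j]$ has argument within $1/50$ of $\Theta-j\pi$. The other simple objects of $\cA^{(j)}$ have argument within $1/50$ of zero. So $\cA^{(j)}$ gives a chart. These charts agree by Lemma \ref{charts}. At the bottom corners they are $\cA_+$ and $\cA_-$, as for the right and left sides. At $\tau=0$ they extend the lift (a).

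By uniqueness of lifts, all four sides agree with the lift over $D$ at $\tau=\tau_0$. Theorem \ref{hartogs} now lifts $Z^{t,\tau}$ over $D$ for all $\tau\in[0,\tau_0]$, and in particular for $\tau=0$.

\smallskip
\textbf{Step 3.} Take the same $X$ for all walls, large enough for (c) with $Y'=Y$. By Step 2 and (c), every vertical segment $0<ty\le Y$ lifts, starting from (a). Hence the strip lifts. On its upper edge the lift agrees with (b) for $x\gg0$, and so everywhere. Thus it extends over $\HH$.
\end{proof}

\subsection{The continuity method}
\begin{proof}[Proof of Theorem \ref{halfplane}]
Given $t_0>0$, choose $t_1>t_0$ for which Proposition \ref{large} holds. Consider the rectangle $|x|\le X_1$, $\delta_1\le y\le Y/t_0$, for $t\in[t_0,t_1]$. Its top lifts by (b). Its vertical sides lift by (c) if $X_1$ is large. Its bottom lifts by (a) if $\delta_1$ is small.

At $t=t_1$ these lifts are restrictions of the one in Proposition \ref{large}. By Theorem \ref{hartogs} the rectangle lifts at $t=t_0$. Let $X_1\to\infty$ and $\delta_1\to0$, and use (a) and (b) for the rest of the half-plane.
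\end{proof}

\section{Stability conditions on the core}\label{compact}

\subsection{The limit $t\to0$}
We keep the generic line of Section \ref{half}. Let $\sigma^t_z$ be the lift in Theorem \ref{halfplane}, and let $m^t_z$ be its mass. Let $\ell$ be length in the heart $\cA_\omega$, and let $\mu_z$ be harmonic measure for $\HH$ at $z$.

\begin{prop}\label{limit}
The period $Z_{\eta(z)}$ lifts to a family $\sigma_z\in\Stab(\cF)$ over $\overline\HH\setminus\{x_l\}$, with $\cP(0)=\cA_x\cap\cF$ at real points. Moreover
\begin{equation}\label{poisson}
\log\rho(\sigma_z)\le M+d\int_\R\log^+\frac1{\dist(\eta(x),\Sigma)}\,d\mu_z(x),
\end{equation}
where $M$ does not depend on $\eta_0$ and $\omega$.
\end{prop}

\begin{proof}
For $t\le1$ let $\ell_t$ be length in $\cA_\omega$, with weight $1$ on compact regions and weight $1/t$ on the others. Let $\rho_t(z)=\sup\ell_t/m^t_z$. We estimate $\rho_t$ on the rectangle
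\[
|x|\le X_1/t,\qquad0\le y\le Y/t ,
\]
where $X_1$ is large and fixed, and $t$ is small.

At a real point put $r=\min(1,\dist(\eta(x),\Sigma))$. Each vertex has distance at least $cr$ from the hyperplanes not containing it. So each region contains a ball of radius $cr$ near a vertex. A noncompact region also contains the translates of this ball along a ray. Hence
\[
\int_\beta e^{-t\xi}\ge c\,r^d\,e^{-O(t(1+|\eta(x)|))}\cdot
\begin{cases}1&\beta\text{ compact,}\\ 1/t&\beta\text{ noncompact.}\end{cases}
\]
Wall-crossing preserves $\cF$. So $\ell_t$ is at most a constant times the analogous weighted length in $\cA_x$. Only finitely many sequences of walls can occur, so the constant is independent of the line. Thus
\[
\log\rho_t(x)\le M+d\log(1/r)+O(t(1+|\eta(x)|)).
\]
For fixed $E\in\cF$ we likewise have $\log m^t_x(E)\le O(1+\log(1+|x|)+t|x|)$.

On the other three sides, (b) and (c) show that $t^dZ^t_z$ and its lift stay in a compact family as $t\to0$. So there $\log\rho_t$ and $\log m^t_z(E)$ are at most $O(\log(1/t))$. These sides have harmonic measure $O(t)$ from a fixed point. Near each $x_l$, the charts in (a) show that both functions grow at most logarithmically, so these points do not affect the maximum principle. Finally,
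\[
\int_{|x|\le X_1/t}t|x|\,d\mu_z(x)=O(t\log(1/t)).
\]
By Proposition \ref{subharmonic}, $\limsup_{t\to0}\log\rho_t(z)$ is at most the right side of \eqref{poisson}. Also $m^t_z(E)$ is bounded as $t\to0$, for each $E\in\cF$. Both bounds are locally uniform on $\overline\HH\setminus\{x_l\}$.

Fix $E\in\cF$ and $z$. The stable factors $F$ of $E$ for $\sigma^t_z$ have $\ell_t(F)\le\rho_t\,m^t_z(E)$, which is bounded. For small $t$ they can therefore contain no noncompact region, so they lie in $\cF$. Their classes range over a finite set, on which $Z^t_z$ is analytic at $t=0$. Hence, for small $t$, two such classes have aligned charges for all $t$ or for none.

Stable objects remain stable nearby. It follows that the Harder--Narasimhan filtration of $E$ is constant for small $t$. Its factors satisfy $|Z^t_z|\ge\ell/\rho_t$. So their charges have nonzero limits and their phases converge.

Let $\cP_z(\phi)$ consist of zero and the objects of $\cF$ whose extreme phases for $\sigma^t_z$ both tend to $\phi$. The required vanishing of morphisms passes to the limit. Grouping the factors above by limiting phase gives Harder--Narasimhan filtrations. So $\cP_z$ is a slicing compatible with $Z_{\eta(z)}$, and its mass is $\lim m^t_z$. This proves \eqref{poisson}, and with it the support property.

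For continuity, fix $E\in\cF$ and let $t$ be small. The phase of each stable factor $F$ changes with $z$ at a rate at most
\[
|\partial_zZ^t_z(F)|/|Z^t_z(F)|=O(\rho_t).
\]
So the extreme phases of $E$ are locally Lipschitz in $z$, with a constant independent of $E$ and $t$. The same holds in the limit, and $\sigma_z$ is continuous.
\end{proof}

\subsection{The moduli space}
\begin{proof}[Proof of Theorem \ref{main}]
For real $\eta\notin\Sigma$ let $\sigma(\eta)$ be the stability condition on $\cF_\eta$ with central charge $Z_\eta$ and $\cP(0)=\cA_\eta\cap\cF_\eta$. Its stable objects of phase zero are the $L_\beta$ with $\beta$ compact. Let $s\in\C$ act on $\Stab$ in the usual way, normalized to multiply central charges by $e^{ds}$. Then $s\cdot\sigma(\eta)$ lies over $Z_{e^s\eta}$.

\smallskip
\textbf{Step 1.} \emph{For each chamber $\fc$, the period lifts to $\Stab(\cF_\fc)$ over the tube $T_\fc=\R^n+\ii\,\fc$.}

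At $\ii\,\omega$, for $\omega\in\fc$, take $(\pi\ii/2)\cdot\sigma(\omega)$. It suffices to lift each segment $r\eta_0+\ii\,\omega$, $0\le r\le1$, from this point.

For generic $(\eta_0,\omega)$, Proposition \ref{limit} does this after rescaling by $r$, with $z=\ii/r$. Indeed $z^{-d}Z_{\eta(z)}\to Z_\omega$ as $|z|\to\infty$. So by uniqueness of lifts, $\sigma_z$ is a small deformation of $(\log z)\cdot\sigma(\omega)$ for large $|z|$.

The equation of each wall restricts to an affine function of $x$ with slope bounded away from zero, locally uniformly in $\omega\in\fc$. Hence the integral in \eqref{poisson} is locally bounded in $(\eta_0,\omega,z)$. So balls of a locally uniform radius lift about the points of all generic segments. An arbitrary segment lies in these balls for a nearby generic segment, and therefore lifts.

\smallskip
\textbf{Step 2.} \emph{The lifts are compatible.} By the action of $\C$, each rotated tube $e^{\ii\theta}T_{\fc'}$ also lifts. Let $0<\theta<\pi$, and let $\eta_0+\ii\,\omega$ be a generic point of $T_\fc\cap e^{\ii\theta}T_{\fc'}$. Write
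\[
e^{-\ii\theta}(\eta_0+\ii\,\omega)=\eta_0'+\ii\,\omega'.
\]
Then
\[
\eta_0+z\omega=\chi(z)\,(\eta_0'+z'\omega'),\qquad\chi(z)=\cos\theta+z\sin\theta,\qquad z'=\frac{z\cos\theta-\sin\theta}{\chi(z)} .
\]
The map $z\mapsto z'$ is an automorphism of $\HH$ fixing $\ii$, and $\chi(\ii)=e^{\ii\theta}$.

Apply Proposition \ref{limit} to both lines, and act on the second family by $\log\chi(z)$. At a generic real $x$ with $\chi(x)>0$, both families equal $\sigma(\eta(x))$. Here $\cF_\fc$ and $\cF_{\fc'}$ are each identified with $\cF_{\eta(x)}$ by wall-crossing equivalences. So the families agree on $\HH$, and in particular at $z=\ii$.

The overlap of the two tubes is convex. Hence their lifts agree on all of it, under an equivalence $\cF_\fc\cong\cF_{\fc'}$ which preserves every $Z_\lambda$.

\smallskip
\textbf{Step 3.} If $\lambda\notin\Sigma$, then $\Im(e^{-\ii\theta}\lambda)\notin\Sigma$ for all but finitely many $\theta$ modulo $\pi$. So any path in $\C^n\setminus\Sigma$ is covered by finitely many rotated tubes, with consecutive angles distinct modulo $\pi$. By Steps 1 and 2, every path starting at the real base point $\eta$ lifts to $\Stab(\cF_\eta)$, starting at $\sigma(\eta)$.

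The monodromy theorem gives a lift on the universal cover. It descends to $\widetilde\cM$ because $Z_\lambda$ is invariant under translations. It is holomorphic because $Z_\lambda$ is.
\end{proof}

\end{document}
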